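\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoA}{Theorem}
\renewcommand{\thetheoA}{\Alph{theoA}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\Ad}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\oo}{\mathfrak o}
\newcommand{\pp}{\mathfrak p}
\newcommand{\dd}{\mathfrak d}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\bG}{\mathbf G}
\newcommand{\bT}{\mathbf T}
\newcommand{\bD}{\mathbf D}
\newcommand{\bn}{\mathbf n}
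\newcommand{\op}{\operatorname}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Eb}{\overline E}

\title[Mazur's conjecture at primes of higher degree]{Mazur's conjecture for Hilbert modular forms at primes of higher degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K/F$ be a CM extension and let $\pp$ be a prime of $F$ of local degree $d\geq 2$. Fix a Hilbert newform of parallel weight two and trivial character, without complex multiplication by $K$. We prove that, among the $h$ anticyclotomic characters of conductor dividing $\mf c\pp^N$, all but $O(h^{1-1/d})$ give an $L$-function that vanishes at the centre to order at most one. There is no hypothesis on $\pp$ or on the level, and the exponent is optimal for $d=2$. We deduce an asymptotic formula for Mordell--Weil ranks in ring class towers.
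\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Mazur's conjecture over totally real fields}

Mazur \cite{Ma} conjectured that the twists of an elliptic curve over $\QQ$ by anticyclotomic characters of $p$-power conductor almost always vanish at the centre to the least order allowed by the functional equation. Rohrlich \cite{Ro} treated curves with complex multiplication. Vatsal \cite{Va} and Cornut \cite{Co} treated the general case by using Ratner's theorem on unipotent flows.

Cornut and Vatsal \cite{CV05,CV07} extended the problem to a totally real field $F$ and a prime $\pp$ of $F$, where one again expects minimal vanishing for generic characters. Under some coprimality hypotheses they proved that, for each large $N$, at least \emph{one} character of conductor $\pp^N$ with a prescribed tame part has this property. See also \cite{AN}.

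What follows from one character depends on $d=[F_\pp:\QQ_p]$. If $d=1$, its Galois conjugates account for a positive proportion of all characters, and one obtains nonvanishing with finitely many exceptions; Hung \cite{Hung} has a mod $\ell$ refinement in this case. If $d>1$, a Galois orbit contains only about $h^{1/d}$ of the $h$ characters. When the form is ordinary at $\pp$, the toric periods and CM points are interpolated by bounded $p$-adic measures, and the nonvanishing of one value forces generic nonvanishing; see \cite{Ho,VO}. No such measure is available at a nonordinary prime. For nonordinary $\pp$ with $d>1$, we know of no earlier result that gives even a positive proportion of the characters.

In this paper we prove generic nonvanishing at every prime with $d>1$. In place of a bounded measure we use the $p$-adic Banach space representation of $\op{PGL}_2(F_\pp)$ that the form generates in completed cohomology.

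\subsection{The main theorems}

\subsubsection{Central values and derivatives}

Let $K$ be a totally imaginary quadratic extension of $F$, with quadratic character $\eta$. Let $\pi$ be a cuspidal automorphic representation of $\op{PGL}_2(\Ad_F)$ of parallel weight two. Fix a prime $\pp\mid p$ of $F$ and an ideal $\mf c$ prime to $\pp$. Let $\mc X_N$ be the group of ring class characters of $K$ of conductor dividing $\mf c\pp^N$ that are trivial on $\Ad_F^\times$. Its order $h_N$ has the size of $(\mathrm N\pp)^N$. Let $K_N/K$ be the abelian extension with character group $\mc X_N$.

For $\chi\in\mc X_N$, the Rankin--Selberg $L$-function $L(s,\pi,\chi)$ is self-dual with centre $s=1/2$. The parity of its order of vanishing there is given by a sign $\epsilon(\pi,\chi)$.

\begin{theoA}\label{thmA}
Assume that $d=[F_\pp:\QQ_p]\geq2$ and $\pi\not\simeq\pi\otimes\eta$. Then
\[
\#\{\chi\in\mc X_N:\op{ord}_{s=1/2}L(s,\pi,\chi)\geq2\}=O\bigl(h_N^{1-1/d}\bigr).
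\]
\end{theoA}

\begin{remark}
\begin{itemize}
\item[(i)] The prime $p$ may be $2$, and $\pp$ may ramify in $F/\QQ$ or in $K/F$. The component $\pi_\pp$ and the residual Galois representation are arbitrary.
\item[(ii)] The exceptional set can be infinite. For $d=2$ it can have size $\gg h_N^{1/2}$ (Proposition \ref{sharp}), so the exponent is optimal in that case. We do not know the optimal exponent for $d\geq3$.
\item[(iii)] The implied constant depends on $\pi$, $K$, $\pp$ and $\mf c$. The proof does not make it effective.
\end{itemize}
\end{remark}

\begin{corollary}\label{corrank}
Let $A/F$ be a modular elliptic curve without complex multiplication, attached to $\pi$. If $d\geq2$, then
\[
\op{rank}A(K_N)=\#\{\chi\in\mc X_N:\epsilon(\pi,\chi)=-1\}+O\bigl(h_N^{1-1/d}\bigr).
\]
\end{corollary}

\subsubsection{Toric eigenvectors in Banach space representations}

The main ingredient is local. Let $\Pi$ be an admissible unitary Banach space representation of $\op{PGL}_2(F_\pp)$ whose locally analytic vectors have the infinitesimal character of the trivial representation. Let $V\subset\Pi$ be an infinite-dimensional absolutely irreducible smooth subrepresentation. For a sufficiently ramified character $\xi$ of a small open subgroup of a maximal torus, we define in \S\ref{sec:toric} a $\xi$-eigenvector $v_\xi$. It is a sum of translates of a fixed vector of $V$, with roots of unity as coefficients. Its norm is therefore bounded above, but a priori it could be very small.

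\begin{theoA}\label{thmB}
The norms $\|v_\xi\|$ are bounded below by a positive constant independent of $\xi$.
\end{theoA}

Theorem \ref{local} is a more precise form of this statement. It also shows that $v_\xi$ varies analytically with $\xi$, without growth, on polydiscs that contain a fixed proportion of the characters of a given conductor.

\subsection{Outline of the proofs}

\subsubsection{The local theorem}

We build $v_\xi$ in steps, summing each time over $p^d$ cosets in the torus. We show that the $j$-th step loses at most $O(p^{-j})$ in valuation, so the total loss is bounded. To do this we introduce an auxiliary analytic norm in which the $p^d$ summands are orthogonal. This norm is close to the original one on toric eigenvectors, because a certain fibre of the graded module of the dual of $\Pi$ is finite-dimensional.

The finiteness comes from the Casimir operators. The idea of turning their symbols into relations on the graded module is due to Sorgdrager \cite{So}, who used it to bound Gelfand--Kirillov dimensions. Relations of this kind first appeared in \cite{BHHMS}, and Zhao and Hu \cite{ZH} use them to prove finite generation over a ramified torus. We need a different filtration, adapted to a character of finite order, and we give full proofs.

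\subsubsection{The global theorem}

On each of boundedly many polydiscs, the toric period is the value of a polynomial. The local theorem bounds this polynomial from above. The equidistribution theorem of Cornut and Vatsal bounds it from below on a smaller polydisc. Together the two estimates bound the degree of its reduction, and a polynomial with this property has few zeros among points of finite order. For derivatives we detect CM points by their supersingular reductions, as in \cite{Co,CV07}. By defining the norm on $V$ through these reductions, we avoid Ihara's lemma.

\subsection{Organization of the paper}

Section \ref{sec:prelim} contains the algebraic preliminaries. Theorem \ref{thmB} and the estimate for zeros are proved in \S\ref{sec:local}. Theorem \ref{thmA} is proved in \S\ref{sec:global}, for values and derivatives together. In \S\ref{sec:rank} we prove Corollary \ref{corrank} and the optimality for $d=2$.

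\subsection{AI declaration}

The proofs and the text were produced by an AI system.

\subsection{Notation}

Put $L=F_\pp$, with ring of integers $\oo$. Let $G=\op{PGL}_2(L)$ and let $G^+$ be the image of $\op{SL}_2(L)$, an open normal subgroup of finite index. Let $G_j$ be the image of $1+p^j\op M_2(\oo)$. We write
\[
\mathsf e=\bigl(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\bigr),\quad
\mathsf h=\bigl(\begin{smallmatrix}1&0\\0&0\end{smallmatrix}\bigr),\quad
\mathsf f=\bigl(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\bigr),\quad
u(b)=\bigl(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\bigr),\quad
g_k=\diag(p^k,1).
\]

The coefficient field $E$ is a sufficiently large finite extension of $\QQ_p$, with integers $\OO$, uniformizer $\varpi$ and residue field $\FF$. For a finite extension $E'$ we use $\OO'$, $\varpi'$ and $\FF'$. We normalize $\val(p)=1$ and $|p|=p^{-1}$, and we fix an isomorphism $\Eb\simeq\CC$. For $x_0\in\Eb^d$, let $\bD(x_0,r)$ be the polydisc on which $\val(x_i-x_{0,i})\geq r$ for all $i$.

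The algebra $\op{Lie}(G)\otimes_{\QQ_p}E$ is a product of copies of $\mf{pgl}_2$ indexed by the embeddings $\sigma:L\to E$. Its Casimir elements are
\[
\Omega_\sigma=\mathsf h_\sigma^2+\mathsf h_\sigma+\mathsf f_\sigma\mathsf e_\sigma.
\]

Fix a generator $\dd$ of the different of $L/\QQ_p$ and an injective character $\psi_p$ of $\QQ_p/\ZZ_p$. Put $\psi(x)=\psi_p(\Tr(x/\dd))$. Choose $\ZZ_p$-bases $(\alpha_i)$ and $(\beta_i)$ of $\oo$ that are dual for the pairing $\Tr(xy/\dd)$, with $\beta_1=1$. Then $\psi(\alpha_1/p^j)$ has order $p^j$, while $\psi(\alpha_i/p^j)=1$ for $i\geq2$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Weighted distribution algebras}

Fix an integer $a>(d+1)\val(\dd)$ and put $\omega=p^a$. Fix $s\geq3$ such that $p^s>2\omega$ and $G_s\subset G^+$. The group $H=G_s$ is uniform, and $H^{p^i}=G_{s+i}$.

For $\varepsilon\in L$ put $\tau_\varepsilon(b)=\exp(b(\mathsf e+\varepsilon\mathsf f))$ whenever the series converges. Thus $\tau_0=u$. We call $\varepsilon$ \emph{small} if $\tau_\varepsilon(b)\in u(b)G_{2s}$ for all $b\in\oo$. For small $\varepsilon$ and $1\leq i\leq d$, put
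\[
W_i=\exp(p^s\alpha_i\mathsf f)-1,\qquad Y_i=\exp(p^s\alpha_i\mathsf h)-1,\qquad X_i=\tau_\varepsilon(p^s\alpha_i)-1.
\]
Every element of $\OO[[H]]$ is uniquely a power series in the ordered monomials $\mathbf b^{\bn}=W^{\bn_1}Y^{\bn_2}X^{\bn_3}$. Give weight $\omega$ to $X_2,\dots,X_d$ and weight $1$ to the other variables. Let $|\bn|$ be the weight of $\mathbf b^\bn$.

For $z\in\OO'$ with $0<\val(z)\leq1/(2\omega)$, put
\[
D_z=\Bigl\{\sum_\bn\lambda_\bn z^{-|\bn|}\mathbf b^\bn:\lambda_\bn\in\OO',\ \lambda_\bn\to0\Bigr\}.
\]
We write $w_i,y_i,x_i$ for the variables divided by $z$ to the power of their weights, and also for the reductions of these elements. Let $S=\FF[w_i,y_i,x_i]$, graded by weight.

\begin{lemma}\label{Dz}
The module $D_z$ is an $\OO'$-algebra containing $\OO[[H]]$, and $D_z/\varpi'=S\otimes\FF'$. Neither $D_z$ nor this identification depends on $\varepsilon$. For $b\in\oo$, the automorphism $\lambda\mapsto\tau_\varepsilon(b)^{-1}\lambda\tau_\varepsilon(b)$ preserves $D_z$. On the reduction it fixes every $x_i$ and sends
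\[
y_i\longmapsto y_i+\Tr(\alpha_ib/\dd)\,x_1.
\]
\end{lemma}

\begin{proof}
Put $\rho=\val(z)$. Let $\op{Fil}^t\subset\OO'[[H]]$ be the closed span of the elements $\lambda P$, where $P$ is a product of the variables in any order and $\val(\lambda)+\rho\op{weight}(P)\geq t$. This filtration is multiplicative.

Let $I$ be the augmentation ideal. An element $g\in G_{2s}$ is a $p^s$-th power in $H$, so
\begin{equation}\label{deep}
g-1\in I^{p^s}+pI\subset\op{Fil}^{(2\omega+1)\rho}.
\end{equation}
Since $[H,H]\subset G_{2s}$, interchanging two variables raises the filtration by at least $\rho$. By successive reordering, $\op{Fil}^t$ consists of the ordered series all of whose terms satisfy the defining inequality, and the graded ring is a commutative polynomial ring. Now $D_z$ is the unit ball in the completion of $\OO'[[H]][1/p]$, which gives the first assertion. Independence of $\varepsilon$ follows from \eqref{deep}.

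For the last assertion we may take $\varepsilon=0$, because $H\subset1+zD_z$ acts trivially on the reduction. Conjugation by $u(b)$ fixes the $X_i$ and preserves $H$, so it preserves the filtration. Finally,
\[
u(-b)\diag(t,1)u(b)=u((t-1)b)\diag(t,1).
\]
For $t=\exp(p^s\alpha_i)$, the $\alpha_1$-coordinate of $(t-1)b/p^s$ is congruent to $\Tr(\alpha_ib/\dd)$ modulo $p$. The other coordinates contribute multiples of $X_l/z=z^{\omega-1}x_l$ with $l\geq2$, and these reduce to zero.
\end{proof}

The same argument shows that the weight filtration on $\FF[[H]]$ has graded ring $S$. The inclusion $\OO[[H]]\subset D_z$ extends to a homomorphism $D(H,E)\to D_z[1/p]$ from the algebra of locally analytic distributions.

\subsection{Graded modules}

Let $M$ be a finitely generated right $\OO[[H]]$-module without $p$-torsion. Filter $M/\varpi$ by the submodules $(M/\varpi)\op{Fil}^n\FF[[H]]$, and let $\mathsf N$ be the graded module. It is a finite $S$-module generated in degree zero. Let $M_z$ be the image of $M\otimes_{\OO[[H]]}D_z$ in $M\otimes_{\OO[[H]]}D_z[1/p]$. The next lemma is a weighted form of a result in \cite[\S5]{So}, which goes back to \cite{ST}.

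\begin{lemma}\label{graded}
If $\val(z)$ is sufficiently small, then $M_z/\varpi'=\mathsf N\otimes\FF'$.
\end{lemma}

\begin{proof}
Choose an exact sequence $F_2\to F_1\to F_0\to\mathsf N\to0$ with $F_i$ finite graded free and $F_0$ generated in degree zero. It lifts to an exact sequence of filtered $\FF[[H]]$-modules. Since $M$ is flat over $\OO$, it lifts further to an exact sequence over $\OO[[H]]$ ending in $M$.

Divide each basis vector by $z$ to the power of its degree. If $\val(z)$ times the largest degree is less than $\val(\varpi)$, we obtain a complex of free $D_z$-modules that reduces to $F_\bullet\otimes\FF'$. The reduction is exact at $F_1$, so the cokernel of the last map has no $\varpi'$-torsion. This cokernel is therefore $M_z$.
\end{proof}

\subsection{Zeros on a grid}

\begin{lemma}\label{grid}
Let $P\in\OO'[y_1,\dots,y_d]$ have nonzero reduction of degree at most $D$. If $Z_1,\dots,Z_d\subset\OO'$ each have $Q$ elements, then $P$ has at most $DQ^{d-1}$ zeros in $\prod Z_i$.
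\end{lemma}

\begin{proof}
Put $P_i=\prod_{c\in Z_i}(y_i-c)$. The number of zeros is the rank of the finite $\OO'$-module $\OO'[y]/(P,P_1,\dots,P_d)$. Its reduction is spanned by the monomials with all exponents less than $Q$ that are not divisible by the leading monomial of $\overline P$, for a fixed graded order. There are at most $DQ^{d-1}$ of these.
\end{proof}

\section{Toric eigenvectors in Banach space representations}\label{sec:local}

Throughout this section, $\Pi$ is an admissible unitary $E$-Banach space representation of $G$ such that every $\Omega_\sigma$ kills $\Pi^{\rm la}$. We assume that $\Pi$ contains a dense smooth subrepresentation $V$ that is absolutely irreducible and infinite-dimensional.

\begin{definition}
A norm $\|\cdot\|$ on $V$ is \emph{controlled} if it is $G^+$-invariant, takes values in $|E|$, and is bounded above by a multiple of the norm of $\Pi$.
\end{definition}

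Fix a controlled norm, and let $M$ be the set of linear forms $\mu$ on $V$ with $|\mu(v)|\leq\|v\|$ for all $v$. It is a bounded right $\OO[[H]]$-submodule of the dual $\Pi'$, hence finitely generated. We have $\|v\|=\max_{\mu\in M}|\mu(v)|$, and we use this formula to extend the norm to $V_{\Eb}=V\otimes\Eb$. The extension is the tensor product norm. It is therefore computed by any family of $E$-valued linear forms that computes the norm on $V$.

By \cite[Thms. 5.2 and 7.1]{ST}, the module $M\otimes D(H,E)$ embeds in the dual of $\Pi^{\rm la}$. The central elements $\Omega_\sigma$ therefore kill $M_z[1/p]$.

\subsection{The Casimir relations}

\begin{proposition}\label{fibre}
The $\FF$-vector space $\mathsf N_1=\mathsf N/(x_1-1,x_2,\dots,x_d)$ is finite-dimensional.
\end{proposition}

\begin{proof}
Take $\varepsilon=0$, and let $\rho=\val(z)$ be small. Put $\lambda(\rho)=\min_{i\geq0}(p^i\rho-i)$ and choose $c\in E'$ with $\val(c)=-\lambda(\rho)$. We may assume that $\val(c)\geq a$. The elements
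\[
\mc E_i=c\log(1+X_i),\qquad\mc H_i=c\log(1+Y_i),\qquad\mc F_i=c\log(1+W_i)
\]
lie in $D_z$. Since $\lambda(\omega\rho)\geq\lambda(\rho)+a$, we have $\mc E_i\in p^aD_z$ for $i\geq2$.

Put $\mc E_\sigma=\sum_i\sigma(\beta_i)\mc E_i$, and define $\mc H_\sigma$ and $\mc F_\sigma$ in the same way. By duality of the bases, these three elements are $cp^s\sigma(\dd)$ times $\mathsf e_\sigma$, $\mathsf h_\sigma$ and $\mathsf f_\sigma$. Moreover $\mc H_l=\sum_\sigma\sigma(\alpha_l/\dd)\mc H_\sigma$, and similarly for $\mc F_l$. Since $\beta_1=1$, the vanishing of $\Omega_\sigma$ gives an element $R_\sigma\in D_z$ such that
\begin{equation}\label{casimir}
M_z\,(\mc H_\sigma^2+\mc F_\sigma\mc E_1+p^aR_\sigma)=0.
\end{equation}
We use this relation for two choices of $z$.

First choose $\rho$ so that the minimum defining $\lambda(\rho)$ is attained at a single $i$. Then $\mc E_1,\mc H_l,\mc F_l$ reduce to a common nonzero scalar times $x_1^{p^i},y_l^{p^i},w_l^{p^i}$. Multiply \eqref{casimir} by $\sigma(\alpha_l/\dd)$ and sum over $\sigma$. Since $a>\val(\dd)$, Lemma \ref{graded} shows that a power of
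\begin{equation}\label{wrel}
w_lx_1+\sum_{i',i''}\Tr(\alpha_l\beta_{i'}\beta_{i''}/\dd)\,y_{i'}y_{i''}
\end{equation}
kills $\mathsf N$.

Next take $z=\zeta-1$, where $\zeta$ is a root of unity of large $p$-power order. Then $\mc E_1\in D_z[1/p](x_1-1)$. The $d$ elements $\mc H_\sigma$ commute, so
\[
\mc H_l^{d+1}=\sum_\sigma Q_\sigma\mc H_\sigma^2
\]
with $Q_\sigma\in\sigma(\dd)^{-(d+1)}D_z$. By \eqref{casimir} and the choice of $a$, there is $R\in\varpi'D_z$ such that
\[
M_z(\mc H_l^{d+1}+R)\subset M_z[1/p](x_1-1).
\]
The element $x_1-1$ acts injectively on the graded module $\mathsf N\otimes\FF'$. Hence $M_z/M_z(x_1-1)$ has no $\varpi'$-torsion, and the left side above lies in $M_z(x_1-1)$. It follows that the reduction of $\mc H_l^{d+1}$ kills $(\mathsf N\otimes\FF')/(x_1-1)$. This reduction is a nonzero polynomial in $y_l$ alone.

Thus every $y_l$ acts on $\mathsf N_1$ as an operator algebraic over $\FF$. By \eqref{wrel}, so does every $w_l$. Since $\mathsf N_1$ is finite over $\FF[w_l,y_l]$, it is finite-dimensional.
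\end{proof}

\subsection{Orthogonality of translates}

For $j>s$ and small $\varepsilon$, let $\mc V_{j,\varepsilon}$ be the space of $G_j$-fixed vectors $v\in V_{\Eb}$ such that
\[
\tau_\varepsilon(b)v=\psi(b/p^j)v\qquad\text{for all }b\in p^s\oo.
\]

\begin{proposition}\label{orth}
There are constants $C$, $s'\geq s$ and $j_1$ such that the following hold for all $j\geq j_1$, all small $\varepsilon$ and all nonzero $v\in\mc V_{j,\varepsilon}$.
\begin{itemize}
\item[(i)] We have $\|(g-1)v\|<\|v\|$ for $g\in G_{s'}$.
\item[(ii)] Suppose that $v$ is fixed by $\diag(1+p^{j-1}\oo,1)$. Let $b$ run over representatives of $\oo/p$, and let the $c_b\in\Eb$ satisfy $|c_b|=1$. Then
\[
\Bigl\|\sum_bc_b\tau_\varepsilon(b)v\Bigr\|\geq p^{-Cp^{-j}}\|v\|.
\]
\end{itemize}
\end{proposition}

\begin{proof}
Put $z=\psi(p^{s-j}\alpha_1)-1$, so that $\val(z)=p^{s+1-j}/(p-1)$. Choose $E'$ containing $z$ and the $c_b$, with $v\in V\otimes E'$. We have $x_1v=v$ and $x_iv=0$ for $i\geq2$. On the finite-dimensional space $(V\otimes E')^{G_j}$, the operators $y_i$ and $w_i$ are killed by the monic integral polynomial
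\[
\prod_{\zeta^{p^{j-s}}=1}\bigl(T-(\zeta-1)/z\bigr).
\]
The vectors $z^{-|\bn|}\mathbf b^\bn v$ therefore form a bounded set, and $D_z$ acts by continuity on $E'[H]v$. Define
\[
\|v\|_z=\max_{\lambda\in D_z}\|\lambda v\|=\max_{\mu\in M_z}|\mu(v)|\geq\|v\|.
\]

Scale $v$ so that $\|v\|_z=1$. By Lemma \ref{graded}, $v$ induces a nonzero linear form $\overline v$ on $\mathsf N\otimes\FF'$, and this form factors through $\mathsf N_1\otimes\FF'$. By Proposition \ref{fibre}, there is a constant $C_1$ such that $\mathsf N_1$ is spanned by the image of the part of $\mathsf N$ of degree at most $C_1$. Hence $|\mu(\mathbf b^\bn v)|=|z|^{|\bn|}$ for some $\mu\in M$ and some $|\bn|\leq C_1$. Since $\|\mathbf b^\bn v\|\leq\|v\|$, we obtain
\begin{equation}\label{compare}
|z|^{C_1}\|v\|_z\leq\|v\|\leq\|v\|_z\qquad\text{for all }v\in\mc V_{j,\varepsilon}.
\end{equation}

(i) Choose $s'$ with $p^{s'-s}>C_1$. For $g\in G_{s'}$ and large $j$, we have $g-1\in I^{p^{s'-s}}+pI\subset z^{C_1+1}D_z$. Now apply \eqref{compare}.

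(ii) The hypothesis gives $(1+Y_i)^{p^{j-s-1}}v=v$. Every $p^{j-s-1}$-th root of unity $\zeta$ satisfies $|\zeta-1|<|z|$, so a power of $y_i$ kills $\overline v$.

The vector $\tau_\varepsilon(b)v$ lies in $\mc V_{j,\varepsilon}$. By Lemma \ref{Dz} it has $\|\cdot\|_z$-norm one, and its reduction is killed by a power of $y_i-\Tr(\alpha_ib/\dd)$ for each $i$. These systems of generalized eigenvalues are distinct for distinct $b\in\oo/p$, so the reductions are linearly independent. The sum in (ii) therefore has $\|\cdot\|_z$-norm one. By \eqref{compare}, its norm is at least $|z|^{C_1}\geq|z|^{C_1}\|v\|$.
\end{proof}

\subsection{The vectors $v_\xi$}\label{sec:toric}

Fix $\varepsilon_0\in L^\times$. For large $k$ put
\[
T_k=\tau_{\varepsilon_0}(p^k\oo)\simeq\ZZ_p^d.
\]
These groups are open in the maximal torus attached to $L[\mathsf e+\varepsilon_0\mathsf f]$, and $T_{k+1}=T_k^p$. A character $\xi$ of $T_k$ has \emph{level} $n>k$ if
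\[
\xi(\tau_{\varepsilon_0}(b))=\psi(y_0b/p^n)\qquad\text{for some }y_0\in\oo^\times.
\]

Let $v_\circ\in V_{\Eb}$ be the characteristic function of $\oo^\times$ in the $\psi$-Kirillov model. It is fixed by $u(\oo)$ and $\diag(\oo^\times,1)$. For large $n$ the vector $g_nv_\circ$ is fixed by $T_n$, and for $\xi$ of level $n$ we put
\[
v_\xi=\sum_{t\in T_k/T_n}\xi(t)^{-1}\,t\,g_nv_\circ.
\]

\begin{theorem}\label{local}
For every controlled norm there are $c>0$ and integers $k_0,j_0,s'$ such that the following hold for all $k\geq k_0$ and all characters $\xi$ of $T_k$ of level $n\geq k+j_0$.
\begin{itemize}
\item[(i)] We have $\|v_\xi\|\geq c$.
\item[(ii)] We have $\|(g-1)v_\xi\|<\|v_\xi\|$ for $g\in g_kG_{s'}g_k^{-1}$.
\item[(iii)] Let $t_1,\dots,t_d$ be a basis of $T_k$. For a character $\xi'$ put $X_{\xi'}=(\xi'(t_i)^{-1})_i$, and let $r=p^{j_0+k-n}$. There is a polynomial $v(X)$ in $d$ variables, with coefficients in $V_{\Eb}$, such that
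\[
\|v(X)\|\leq\|v_\xi\|\qquad\text{for }X\in\bD(X_\xi,r),
\]
and $v(X_{\xi'})=v_{\xi'}$ whenever $\xi'$ has finite order and $X_{\xi'}\in\bD(X_\xi,pr)$.
\end{itemize}
\end{theorem}

\begin{proof}
There are only finitely many norms $v\mapsto\|gv\|$ with $g\in G$, and all of them are controlled. Choose the constants in Proposition \ref{orth} to work for all of them. Choose $j_0\geq j_1$ such that $R=p^{j_0}\geq2C$ and $G_{j_0}$ fixes $v_\circ$. Then $G_j$ fixes $g_jv_\circ$ for every $j\geq j_0$.

For $j_0\leq j\leq n-k$, put
\[
v_j=\sum_{t\in T_{n-j}/T_n}\xi(t)^{-1}\,t\,g_nv_\circ,\qquad\nu_j=\|v_j\|.
\]
Let $g'_l=\diag(p^l/y_0,1)$ and $\varepsilon_l=\varepsilon_0p^{2l}/y_0^2$. Then
\[
(g'_l)^{-1}\tau_{\varepsilon_0}(p^lb/y_0)g'_l=\tau_{\varepsilon_l}(b).
\]
Choose $k_0$ so that, for $l\geq k_0$, the element $\varepsilon_l$ is small and $\tau_{\varepsilon_l}(b)\in u(b)G_{j_0}$ for $b\in\oo$. With $\varepsilon=\varepsilon_{n-j}$, we have
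\[
\widetilde v_j:=(g'_{n-j})^{-1}v_j=\sum_{b\in\oo/p^j}\psi(-b/p^j)\,\tau_\varepsilon(b)g_jv_\circ\in\mc V_{j,\varepsilon}.
\]

For $j=j_0$ we may replace $\tau_\varepsilon$ by $u$. Hence $\widetilde v_{j_0}$ is $p^{dj_0}g_{j_0}$ applied to the characteristic function of $1+p^{j_0}\oo$. This is a fixed nonzero vector, so $\nu_{j_0}$ is bounded below independently of $k$ and $\xi$.

For $j>j_0$ we have
\[
\widetilde v_j=\sum_{b\in\oo/p}\psi(-b/p^j)\,\tau_\varepsilon(b)\,g_1\widetilde v_{j-1}.
\]
The vector $g_1\widetilde v_{j-1}=(g'_{n-j})^{-1}v_{j-1}$ is fixed by $g_1G_{j-1}g_1^{-1}$, which contains $G_j$ and $\diag(1+p^{j-1}\oo,1)$. It lies in $\mc V_{j,\varepsilon}$. Proposition \ref{orth}(ii), applied to the norm $v\mapsto\|g'_{n-j}v\|$, gives
\begin{equation}\label{loss}
\nu_j\geq p^{-Cp^{-j}}\nu_{j-1}.
\end{equation}
Since $\sum_jp^{-j}$ converges and $v_\xi=v_{n-k}$, this proves (i). Part (ii) is Proposition \ref{orth}(i) applied to $\widetilde v_{n-k}$.

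For (iii), put $v_{j_0}(X)=v_{j_0}$ and $v_j(X)=S_j(X)v_{j-1}(X)$, where
\[
S_j(X)=\sum_{\mathbf a\in[0,p)^d}(X^{\mathbf a}t^{\mathbf a})^{p^{n-k-j}}.
\]
Then $v_j(X_\xi)=v_j$. Let $v(X)=v_{n-k}(X)$. If $X_{\xi'}\in\bD(X_\xi,pr)$, then $\xi'$ and $\xi$ agree on $T_{n-j_0}$, so $v(X_{\xi'})=v_{\xi'}$.

Now let $X\in\bD(X_\xi,r)$. We use the fact that $\val(x-1)\geq\rho$ implies $\val(x^p-1)\geq p\rho$ when $\rho\leq1/(p-1)$. It shows that $S_j(X)-S_j(X_\xi)$ has operator norm at most $p^{-Rp^{-j}}$. We claim that
\[
\|v_j(X)-v_j\|\leq p^{-Rp^{-j-1}}\nu_j.
\]
This is clear for $j=j_0$. For $j>j_0$, write
\[
v_j(X)-v_j=S_j(X)\bigl(v_{j-1}(X)-v_{j-1}\bigr)+\bigl(S_j(X)-S_j(X_\xi)\bigr)v_{j-1}.
\]
By induction and \eqref{loss}, the norm of the right side is at most
\[
p^{-Rp^{-j}}\nu_{j-1}\leq p^{-(R-C)p^{-j}}\nu_j.
\]
Since $R-C\geq R/p$, the claim follows. Taking $j=n-k$ proves (iii).
\end{proof}

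Theorem \ref{thmB} is part (i), applied to the closure of $V$ and a $G$-invariant norm with values in $|E|$.

\subsection{Zeros of toric periods}

Fix a controlled norm and $k\geq k_0$. Let $\Gamma\simeq\ZZ_p^d$ be a group containing $T_k$ as an open subgroup. For a finite-order character $\chi$ of $\Gamma$, we write $v^\chi$ for the vector attached to $\chi^{-1}|_{T_k}$. The level of $\chi$ is the level of its restriction to $T_k$.

\begin{proposition}\label{zeros}
There is a constant $C'$ with the following property. Let $\chi_1$ have level $n\geq C'$. Let $\mu_\gamma\in M$, for $\gamma\in\Gamma$, satisfy $\mu_{\gamma t}(v)=\mu_\gamma(tv)$ for $t\in T_k$, and assume that
\begin{equation}\label{attain}
\max_\gamma|\mu_\gamma(v^{\chi_1})|=\|v^{\chi_1}\|.
\end{equation}
Then the sum
\[
\sum_{\gamma\in\Gamma/T_k}\chi(\gamma)\mu_\gamma(v^\chi)
\]
vanishes for at most $C'p^{n(d-1)}$ of the characters $\chi$ such that $\chi/\chi_1$ has order dividing $p^{n-k-j_0-1}$.
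\end{proposition}

\begin{proof}
Choose a power $q$ of $p$ and a group $\Gamma'\simeq\ZZ_p^d$ containing $\Gamma$ such that $T_k=\Gamma'^q$. Take a basis $\gamma_1,\dots,\gamma_d$ of $\Gamma'$ and put $t_i=\gamma_i^q$. Extend $\chi_1$ to $\Gamma'$, and let $x_0=(\chi_1(\gamma_i))_i$. Let $v(X)$ and $r$ be given by Theorem \ref{local}(iii) for $\chi_1^{-1}$, and put $\nu=\|v^{\chi_1}\|$.

For $\mathbf a\in[0,q)^d$, let $c_{\mathbf a}(X)=\mu_{\gamma^{\mathbf a}}(v(X))$ if $\gamma^{\mathbf a}\in\Gamma$, and let $c_{\mathbf a}=0$ otherwise. Define
\[
\theta(x)=\sum_{\mathbf a}x^{\mathbf a}c_{\mathbf a}(x^q).
\]
Put $Q=qp^{n-k-j_0-1}$. The characters in the statement extend to distinct points of the grid $x_0\mu_Q^d\subset\bD(x_0,pr/q)$, and the sums in question are the values of $\theta$ at these points. By Theorem \ref{local}(iii),
\begin{equation}\label{upper}
|\theta|\leq\nu\qquad\text{on }\bD(x_0,r/q).
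\end{equation}

To get a lower bound, rewrite
\[
\theta=\sum_{\mathbf a\in[0,q)^d}(x-x_0)^{\mathbf a}c'_{\mathbf a}(x^q).
\]
The families $(c_{\mathbf a})$ and $(c'_{\mathbf a})$ differ by an invertible integral matrix, so \eqref{attain} gives $\max|c'_{\mathbf a}(x_0^q)|=\nu$. Substitute $x=x_0+zy$ with $\val(z)=pr/q$. For large $n$, the polynomial $(x_i^q-x_{0,i}^q)/z^q$ is integral and reduces to $y_i^q$. After scaling, the reduction of the term indexed by $\mathbf a$ therefore lies in $y^{\mathbf a}\FF'[y_1^q,\dots,y_d^q]$. These terms cannot cancel, so
\begin{equation}\label{lower}
\sup_{\bD(x_0,pr/q)}|\theta|\geq|z|^{dq}\nu=p^{-dpr}\nu.
\end{equation}

By \eqref{upper}, a coefficient of total degree $m$ in $\theta(x_0+zy)$ has absolute value at most $p^{-m(p-1)r/q}\nu$. By \eqref{lower}, the coefficients of maximal absolute value thus have degree at most $dqp/(p-1)\leq2dq$. Lemma \ref{grid} now shows that $\theta$ has at most $2dqQ^{d-1}$ zeros on the grid.
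\end{proof}

\section{Nonvanishing: the definite and indefinite cases}\label{sec:global}

We keep the hypotheses of Theorem \ref{thmA}. In particular $F\neq\QQ$.

\subsection{Toric periods and CM points}

Let $\bT$ be the torus $K^\times/F^\times$ over $F$, and let $T_c$ be the maximal compact subgroup of $\bT(\Ad_f^\pp)$. The characters in $\bigcup_N\mc X_N$ have only finitely many restrictions to $T_c$. We fix one of them, say $\chi^\pp$.

Let $\Sigma$ be the set of finite places $w\neq\pp$, nonsplit in $K$, at which $\pi_w$ has no $(\chi_w^\pp)^{-1}$-eigenvector for $\bT(F_w)$. By the theorem of Tunnell and Saito \cite{Tu,Sa}, the set $\Sigma$ is finite. For $w\in\Sigma$, the representation $\pi_w$ is a discrete series whose Jacquet--Langlands transfer has such an eigenvector. At a split place, the Kirillov model provides eigenvectors for every character of the maximal compact subgroup of the torus.

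If $|\Sigma|+[F:\QQ]$ is even, let $B$ be the quaternion algebra ramified at $\Sigma$ and at all real places. This is the \emph{definite case}. Otherwise let $B$ be ramified at $\Sigma$ and at all real places but one. This is the \emph{indefinite case}. Put $\bG=B^\times/F^\times$ and fix an embedding $K\subset B$.

Choose $\varepsilon_0$ with $K_\pp=L[J]$ and $J^2=\varepsilon_0$, and identify $B_\pp$ with $\op M_2(L)$ so that $J=\mathsf e+\varepsilon_0\mathsf f$. After multiplying $J$ by one of finitely many powers of a uniformizer, any sufficiently ramified character has a level in the sense of \S\ref{sec:toric}. It is enough to treat each of these choices of $J$ separately.

The transfer of $\pi$ to $\bG$ has a nonzero vector $v^\pp$ away from $\pp$ on which $T_c$ acts by $(\chi^\pp)^{-1}$. Let $U^\pp$ be a small compact open subgroup fixing it, and let $V$ be an $E$-form of $v^\pp\otimes\pi_\pp$. Write
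\[
\mc G=\bT(F)\backslash\bT(\Ad_f)/(T_c\cap U^\pp)=\Delta\times\Gamma,
\]
with $\Delta$ finite and $\Gamma\simeq\ZZ_p^d$. For large $k$, the group $T_k$ is an open subgroup of $\Gamma$. Let $\Delta_1\subset\Delta$ be the image of $T_c$. Since $\bT(F)$ injects into $\bT(L)$, every element of $\Delta$ with a representative in $\bT(\Ad_f^\pp)$ belongs to $\Delta_1$. Fix representatives $\mc R$ of $\Delta/\Delta_1$, and fix a character $\chi_0$ of $\Delta$ extending $\chi^\pp$.

We now define a lattice $V^0\subset V$, an $\OO$-module $\mc A$, and values $v[tg]\in\mc A$ for $v\in V^0$, $t\in\mc G$ and $g\in G$. They satisfy $(g'v)[tg]=v[tgg']$ for $g'\in G$.

\subsubsection{The definite case}

Here $V$ is a space of functions on $\bG(F)\backslash\bG(\Ad_f)/U^\pp$. Let $V^0$ consist of the $\OO$-valued functions, let $\mc A=\OO$, and let $v[x]$ be the value of $v$ at $x$. Thus $V$ lies in the completed cohomology $\widetilde H^0$ of the tower at $\pp$, taken with coefficients in $E$.

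\subsubsection{The indefinite case}

Let $X_U$ be the compact Shimura curve for $\bG$ of level $U=U^\pp U_\pp$, with Albanese variety $J_U$. Let $A/F$ be the abelian variety attached to $\pi$, chosen so that it carries an action of the ring of integers $\OO_\pi$ of the Hecke field. As in \cite[Ch. 3]{YZZ}, we realize $V$ in
\[
\varinjlim_{U_\pp}\op{Hom}_F(J_U,A)\otimes_{\OO_\pi}E.
\]
Let $V^0$ be its intersection with the corresponding $\OO$-module. Let $\mc T$ be the rank two $\OO$-module obtained from the Tate module $T_pA$. The map $\op{Hom}(J_U,A)\otimes\ZZ_p\to\op{Hom}(T_pJ_U,T_pA)$ is injective with torsion-free cokernel. Hence $V$ embeds in $\widetilde H^1\otimes_\OO\mc T$, and $V^0$ is its unit ball.

Let $\mc K/K$ be the abelian extension with group $\mc G$. The CM points $[tg]$ are defined over $\mc K$, and $\mc G$ acts on them through $t$. Put $\mc A=A(\mc K)\otimes_{\OO_\pi}\OO$.

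The number of geometric components of $X_U$ is bounded as $U_\pp$ shrinks. Choose an unramified prime $\mf q$ whose Hecke operator $T_{\mf q}$ preserves every component at every level. The divisor $(T_{\mf q}-\mathrm N\mf q-1)[x]$ then has degree zero on every component, and we let $v[x]$ be its image under $v$. The operator $T_{\mf q}-\mathrm N\mf q-1$ acts on $V$ by a nonzero scalar.

Almost every prime $\mf l$ of $F$ that is inert in $K$ splits completely in $\mc K/K$. Using two such primes, we see that the torsion subgroup of $A(\mc K)$ is finite, say of order $e$. If a multiple of $P\in A(\mc K)$ is defined over a finite subextension, then so is $eP$. Hence $\mc A$ modulo torsion is a countable union of saturated finite free submodules, and is therefore free.

\subsubsection{The periods}

In both cases, let $\Pi$ be the closure of $V$. It is admissible, and we write $\|\cdot\|_\Pi$ for the norm with unit ball $V^0$. For a character $\chi$ of $\mc G$ with $\chi|_\Delta=\chi_0$ and of large level, put
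\[
P_\chi=\sum_{\gamma\in\Gamma/T_k}\chi(\gamma)\sum_{\delta\in\mc R}\chi_0(\delta)\,v^\chi[\delta\gamma]\in\mc A\otimes\Eb.
\]
Up to a nonzero constant, this is the integral of $\chi(t)v^\chi[t]$ over $\mc G$. If $P_\chi\neq0$ in the definite case, then $L(1/2,\pi,\chi)\neq0$ by Waldspurger's formula \cite{Wa}. If $P_\chi\neq0$ in the indefinite case, then $L(s,\pi,\chi)$ has a simple zero at $1/2$, by the Gross--Zagier formula \cite[Thm. 1.2]{YZZ} and the positivity of the height.

\subsection{The infinitesimal character}

The following statement is a variant of results of Dospinescu--Pa\v sk\=unas--Schraen \cite{DPS} and Pa\v sk\=unas--Quast \cite{PQ}. We recall their argument, because we must allow Eisenstein maximal ideals on Shimura curves.

\begin{proposition}\label{infchar}
Every $\Omega_\sigma$ kills $\Pi^{\rm la}$.
\end{proposition}

\begin{proof}
Put $i=0$ in the definite case and $i=1$ otherwise. The torsion-free group $H$ acts freely on the tower.

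We first show that $\widetilde H^i$ is a quotient of a finite sum of copies of $C(H,E)$. This is clear for $i=0$. For $i=1$, the completed homology $\widetilde H_0$ is finite over $\OO$ and $\dim H\geq3$. Hence $\op{Ext}^l(\widetilde H_0,\OO[[H]])=0$ for $l\leq2$. The Poincar\'e duality spectral sequence \cite{CE} then gives
\[
\widetilde H_1\simeq\op{Hom}(\widetilde H_1,\OO[[H]]).
\]
Thus $\widetilde H_1$ embeds in a finite free module, which proves the claim.

Algebraic functions are dense in $C^{\rm la}(H,E)$ \cite[\S1.3]{DPS}, and passage to locally analytic vectors is exact \cite[Thm. 7.1]{ST}. Therefore the $H$-algebraic vectors are dense in $(\widetilde H^i)^{\rm la}$.

Let $W$ be an irreducible algebraic representation, with $\sigma$-component of dimension $k_\sigma-1$. By \cite{Em}, the space $\op{Hom}_H(W,\widetilde H^i)$ is the cohomology at level $U^\pp H$ with coefficients in $W^\vee$. For $i=1$ this uses the vanishing of the first and second cohomology of a semisimple Lie algebra with finite-dimensional coefficients. The spherical Hecke operators act semisimply on this space. The Galois representation attached to each eigensystem has $\sigma$-Hodge--Tate weights differing by $k_\sigma-1$ \cite{Sk}. On $W$, the element $\Omega_\sigma$ acts by $((k_\sigma-1)^2-1)/4$.

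Localize the completed Hecke algebra at the maximal ideal of $\pi$. It carries a two-dimensional determinant interpolating the Galois representations \cite{Ch}. It therefore receives a map from the universal deformation ring $R$ of the residual determinant of $\op{Gal}(\overline L/L)$. By \cite[Thm. 1.1]{PQ}, there is a function $d_\sigma$ on the generic fibre of $\op{Spf}R$ whose value at each point is the square of the difference of the $\sigma$-Sen weights.

A power of the maximal ideal of $R$ maps the localized completed homology into its product with $(\varpi,I)$. This power therefore acts with norm less than one after base change to each of the Banach algebras $D_r(H,E)$ of \cite{ST}. Hence $d_\sigma$ acts continuously on the localized locally analytic vectors. We have $4\Omega_\sigma=d_\sigma-1$ on the algebraic vectors, and so on all locally analytic vectors by density. On the eigenspace of $\pi$ we have $d_\sigma=1$.
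\end{proof}

\subsection{Norms defined by CM points}

In the definite case, let $\Phi_m$ consist of the identity map of $\mc A=\OO$, for every $m\geq1$.

In the indefinite case, consider the primes $\mf l$ of $F$ that are inert in $K$, omitting a finite set that includes the primes dividing $p\mf q$ and all primes at which our data ramify. Fix a prime of $\overline F$ above each of them, and let $k_{\mf l}$ be the residue field of $K$ at $\mf l$. Let $\Phi_m$ be the set of $\OO$-linear maps $\varphi:\mc A\to\OO$ whose reduction modulo $\varpi^m$ factors through $A(k_{\mf l})\otimes_{\OO_\pi}\OO$ for some such $\mf l$.

In both cases, every $\varphi\in\Phi_m$ has the following property.

\smallskip
\noindent$(*)$ \emph{There are a totally definite quaternion algebra $B_\varphi\supset K$, an identification $B_{\varphi,\pp}=B_\pp$ compatible with $K$, and a level $U_\varphi^\pp$, such that $\varphi(v[tg])$ modulo $\varpi^m$, for $v\in V^0$, depends only on $v$ and on the class of $tg$ in $\bG_\varphi(F)\backslash\bG_\varphi(\Ad_f)/U_\varphi^\pp$.}
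\smallskip

Here $\bG_\varphi=B_\varphi^\times/F^\times$. In the definite case take $B_\varphi=B$. In the indefinite case, $B_\varphi$ is obtained from $B$ by changing the invariants at $\mf l$ and at the split real place. Then $(*)$ follows from the description of the reduction of CM points to supersingular points in \cite[\S11]{Ca} and \cite[\S3]{CV05}, since a morphism to $A$ extends over the smooth model at $\mf l$. That description is given for $B^\times$. It passes to the quotient by the centre because every id\`ele class of $F$ has a representative that is a unit at $\mf l$.

For $v\in V$, define
\[
\|v\|_m=\sup\Bigl|\sum_{\delta\in\mc R}\chi_0(\delta)\,\varphi(v[\delta\gamma g_\delta])\Bigr|,
\]
where $\varphi\in\Phi_m$, $\gamma\in\Gamma$, and the $g_\delta\in G^+$ vary independently. These seminorms are $G^+$-invariant, are bounded by $\|\cdot\|_\Pi$, and decrease with $m$. Let $\|\cdot\|_\infty$ be their limit. By varying a single $g_\delta$ and using the action of $\Delta_1$ on $v$, we obtain
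\begin{equation}\label{difference}
|\varphi(v[tg]-v[tg'])|\leq\|v\|_m\qquad(\varphi\in\Phi_m,\ t\in\mc G,\ g,g'\in G^+).
\end{equation}

\begin{lemma}\label{nonzero}
If $v\in V$ is nonzero, then $v[tg]\neq0$ in $\mc A[1/p]$ for some $t\in\mc G$ and $g\in G^+$.
\end{lemma}

\begin{proof}
Suppose not. In the definite case, strong approximation shows that $\bG(F)\bT(\Ad_f)G^+$ is dense in the kernel of $\eta\circ\op{Nrd}$. Hence $v\cdot(\eta\circ\op{Nrd})=-v$, which gives $\pi\simeq\pi\otimes\eta$.

In the indefinite case, write $v=\sum f_i\otimes c_i$, with $f_i\in\op{Hom}(J_U,A)$ and with the $c_i$ linearly independent over the Hecke field. We may assume that $\eta\circ\op{Nrd}$ is trivial on $U$. All the points $f_i[tg]$ lie in the finite group $A(\mc K)_{\rm tors}$. There are infinitely many points $[tg]$ on each geometric component where $\eta\circ\op{Nrd}=1$, so $x\mapsto f_i[x]$ is constant on these components. Multiplication by $\eta\circ\op{Nrd}$ therefore acts by $-1$ on $f_i^*H^1(A)$. Some $f_i$ is nonzero, so again $\pi\simeq\pi\otimes\eta$.
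\end{proof}

\begin{lemma}\label{kummer}
In the indefinite case, let $P\in\mc A$ be a nontorsion element. There is $c_1>0$ such that, for every $m$, we have $|\varphi(P^t)|\geq c_1$ for some $\varphi\in\Phi_m$ and some $t\in\mc G$.
\end{lemma}

\begin{proof}
Choose a finite extension $K'\subset\mc K$ of $K$ over which $P$ is defined. It is Galois over $F$. Put $K''=K'(A[p^\infty])$, and let
\[
\kappa_P:\op{Gal}(\overline F/K'')\to\mc T
\]
be the Kummer homomorphism. The group $\op{Gal}(K''/K')$ contains a nontrivial homothety \cite{Bo}, so its first cohomology with coefficients in $\mc T[1/p]$ vanishes. Hence $\kappa_P\neq0$, and the same holds for every nontorsion element defined over $K'$.

Let $\iota$ be a complex conjugation, and write $P=P^++P^-$ in $\mc A[1/p]$ with $\iota P^\pm=\pm P^\pm$. For $\sigma\in\op{Gal}(\overline F/K'')$ we have
\[
\kappa_P((\iota\sigma)^2)=(1+\iota)\kappa_{P^+}(\sigma)+(1-\iota)\kappa_{P^-}(\sigma).
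\]
Suppose that this vanishes for every $\sigma$. Then the image of $\kappa_{P^+}$ or of $\kappa_{P^-}$ spans an eigenline of $\iota$ in $\mc T[1/p]$. This line is stable under $\iota$ and under $\op{Gal}(\overline F/K')$. It gives a Hodge--Tate character of odd weight of the Galois group of a number field with a real place. This is impossible, since algebraic Hecke characters of such a field have even weight. So we may fix $\sigma$ with $\kappa_P((\iota\sigma)^2)\neq0$.

Let $m'$ be large. By Chebotarev's theorem, there are infinitely many $\mf l$ with a Frobenius element that agrees with $\iota\sigma$ on $K'$, on $A[p^{m'}]$, and on the $p^{m'}$-division points of generators of $A(K')$. Such a prime is inert in $K$, and $A[p^{m'}]$ is rational over $k_{\mf l}$. The Kummer map
\[
A(k_{\mf l})\otimes_{\OO_\pi}\OO\longrightarrow\mc T/p^{m'}
\]
sends the reduction of $P$ to $\kappa_P((\iota\sigma)^2)$. Passing to our fixed prime above $\mf l$ replaces $P$ by a conjugate $P^t$.

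Compose this map with a coordinate on $\mc T$ that is nonzero on $\kappa_P((\iota\sigma)^2)$. If $m'$ is large in terms of $m$, the resulting map $\mc A\to\OO/\varpi^m$ kills the torsion of $\mc A$. Since $\mc A$ is free modulo torsion, it lifts to some $\varphi\in\Phi_m$. For large $m$, the number $|\varphi(P^t)|$ is the absolute value of the chosen coordinate. The case of small $m$ follows because $\Phi_{m+1}\subset\Phi_m$.
\end{proof}

\begin{proposition}\label{norms}
The seminorms $\|\cdot\|_m$ and $\|\cdot\|_\infty$ are controlled norms.
\end{proposition}

\begin{proof}
It remains to show that $\|v\|_\infty>0$ for nonzero $v\in V^0$. Choose $g'\in G^+$ with $g'v\neq v$. By Lemma \ref{nonzero}, some element $P=v[tgg']-v[tg]$ is not torsion. Now use \eqref{difference}, together with Lemma \ref{kummer} in the indefinite case.
\end{proof}

\subsection{Equidistribution}

We use the theorem of Cornut and Vatsal in the following form. It is the case of a definite algebra in \cite[Cor. 2.10]{CV05}, applied to the points $[g_k]$, whose conductors tend to infinity. Their hypothesis is that the elements of $\mc R$ are pairwise distinct modulo $\pp$-rational elements. It holds because $\Delta$ meets the image of $\bT(\Ad_f^\pp)$ in $\Delta_1$.

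\begin{theorem}[Cornut--Vatsal]\label{CV}
Fix $\varphi\in\Phi_m$ and a compact open subgroup $U_\pp\subset G$. If $k$ is sufficiently large, then for every $\gamma\in\Gamma$ and every family $(g_\delta)_{\delta\in\mc R}$ in $G^+$ there is $\gamma'\in\Gamma$ such that, for all $\delta\in\mc R$, the elements $\delta\gamma'g_k$ and $\delta\gamma g_\delta g_k$ have the same class in
\[
\bG_\varphi(F)\backslash\bG_\varphi(\Ad_f)/U_\varphi^\pp U_\pp.
\]
\end{theorem}

By Propositions \ref{infchar} and \ref{norms}, Theorem \ref{local} applies to all our norms. Let $c$ be its constant for $\|\cdot\|_\infty$, and fix $m$ with $|\varpi|^m\|v_\circ\|_\Pi<c$. For large $k$ and large level, we then have
\begin{equation}\label{precision}
|\varpi|^m\|v_\xi\|_\Pi<c\leq\|v_\xi\|_\infty\leq\|v_\xi\|_m.
\end{equation}

\begin{proposition}\label{attained}
Let $k$ be sufficiently large. For every character $\xi$ of $T_k$ of sufficiently large level, there are $\varphi\in\Phi_m$ and $\gamma'\in\Gamma$ such that
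\[
\Bigl|\sum_{\delta\in\mc R}\chi_0(\delta)\,\varphi(v_\xi[\delta\gamma'])\Bigr|=\|v_\xi\|_m.
\]
\end{proposition}

\begin{proof}
The linear forms defining $\|\cdot\|_m$ generate a submodule of a noetherian $\OO[[H]]$-module. Those attached to a given $\varphi$ are permuted by $H$. Hence finitely many $\varphi$ suffice to compute the norm. Let $s'$ be given by Theorem \ref{local} for $\|\cdot\|_m$. Choose $k$ so that Theorem \ref{CV} holds for these $\varphi$ with $U_\pp=G_{s'+1}$.

Put $v=v_\xi$ and $\nu=\|v\|_m$. Choose one of these $\varphi$, together with $\gamma$ and $(g_\delta)$, at which the supremum defining $\nu$ is attained. Let $\gamma'$ be given by Theorem \ref{CV}. It is enough to show, for each $\delta$, that
\[
|\varphi(v[\delta\gamma']-v[x])|<\nu,\qquad\text{where }x=\delta\gamma g_\delta.
\]

Every element of $G_{s'+1}$ is a $p$-th power in $G_{s'}$. So there is $g\in g_kG_{s'}g_k^{-1}$ such that $\delta\gamma'$ and $xg^p$ have the same class in $\bG_\varphi(F)\backslash\bG_\varphi(\Ad_f)/U_\varphi^\pp$. By $(*)$ and \eqref{precision},
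\[
|\varphi(v[\delta\gamma']-v[xg^p])|<\nu.
\]
Put $v'=(g-1)v$. Then $\|v'\|_m<\nu$ by Theorem \ref{local}(ii), and
\[
v[xg^p]-v[x]=p\,v'[x]+\sum_{i=0}^{p-1}\bigl(v'[xg^i]-v'[x]\bigr).
\]
By \eqref{difference} for $v$, we have $|\varphi(v'[x])|\leq\nu$. By \eqref{difference} for $v'$, each term of the last sum has image of absolute value less than $\nu$. Hence $|\varphi(v[xg^p]-v[x])|<\nu$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}

Fix $m$ and $k$ as above, and let $j_0$ be the constant of Theorem \ref{local} for $\|\cdot\|_m$. Let $n$ be large. The characters $\chi$ of $\mc G$ of level $n$ with $\chi|_\Delta=\chi_0$ are trivial on $T_n$. They therefore lie in a bounded number of cosets of the group of characters of $\Gamma$ of order dividing $p^{n-k-j_0-1}$.

Take one such coset and a character $\chi_1$ of level $n$ in it. Choose $\varphi$ by Proposition \ref{attained} for $\xi=\chi_1^{-1}|_{T_k}$, and put
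\[
\mu_\gamma(v)=\sum_{\delta\in\mc R}\chi_0(\delta)\,\varphi(v[\delta\gamma]).
\]
These forms satisfy the hypotheses of Proposition \ref{zeros} for $\|\cdot\|_m$, and the sum in that proposition is $\varphi(P_\chi)$. Thus $P_\chi\neq0$ for all but $O(p^{n(d-1)})$ characters in the coset.

A character in $\mc X_N$ has level $n$ with $p^{nd}\ll h_N$. Sum over $n$, and over the finitely many choices of $\chi^\pp$, $J$ and $\chi_0$. Since $d\geq2$, the sum over $n$ is geometric. The characters of bounded conductor are finite in number. We conclude that $P_\chi\neq0$ for all but $O(h_N^{1-1/d})$ characters $\chi\in\mc X_N$. For each of these, $L(s,\pi,\chi)$ vanishes to order at most one at $1/2$. \qed

\section{Mordell--Weil ranks and the exceptional set}\label{sec:rank}

\subsection{Proof of Corollary \ref{corrank}}

Let $r_\chi$ be the multiplicity of $\chi$ in $A(K_N)\otimes\CC$. Since $K_N/F$ is generalized dihedral, $r_\chi=r_{\chi^{-1}}$. We use two theorems of Nekov\'a\v r for modular elliptic curves without complex multiplication. If $L(1/2,\pi,\chi)\neq0$, then $r_\chi=0$ \cite{Ne12}. If the $\chi$-component of the image of a CM point on a Shimura curve is nonzero, then $r_\chi=1$ \cite{Ne07}. Hence, whenever $P_\chi\neq0$,
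\[
r_\chi=\tfrac12\bigl(1-\epsilon(\pi,\chi)\bigr).
\]

It remains to bound $r_\chi$ uniformly for the other $O(h_N^{1-1/d})$ characters. Let $\mc S$ be a finite set of places of $K$ containing those above $p\mf c\infty$ and the places of bad reduction. By Kummer theory and reduction modulo the maximal ideal,
\[
r_\chi\leq\dim H^1\bigl(G_{K,\mc S},V_pA\otimes\chi^{-1}\bigr)\leq\dim H^1\bigl(G_{K,\mc S},A[p]\otimes\overline\chi^{\,-1}\bigr).
\]
The Galois group of $\bigcup_NK_N$ over $K$ has an open pro-$p$ subgroup, so only finitely many residual characters $\overline\chi$ occur. This gives the required bound. \qed

\subsection{Optimality for $d=2$}

The following example is the usual consequence of base change and the Heegner hypothesis.

\begin{proposition}\label{sharp}
There are data as in Theorem \ref{thmA}, with $d=2$, for which $\gg h_N^{1/2}$ characters $\chi\in\mc X_N$ satisfy $\op{ord}_{s=1/2}L(s,\pi,\chi)\geq2$.
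\end{proposition}

\begin{proof}
Let $A_0/\QQ$ be an elliptic curve of conductor $N_0$ without complex multiplication. Let $F$ be a real quadratic field of discriminant $D_F$, and let $A_1$ be the corresponding quadratic twist of $A_0$. Choose an imaginary quadratic field $K_0$ in which every prime dividing $N_0D_F$ splits. Choose $p\nmid N_0$ inert in $F$ and unramified in $K_0$. Put $K=FK_0$, $\pp=p\OO_F$ and $\mf c=1$, and let $\pi$ be attached to $A_0/F$.

For a ring class character $\chi'$ of $K_0$ of conductor dividing $p^N$, the character $\chi=\chi'\circ\mathrm N_{K/K_0}$ lies in $\mc X_N$, and
\[
L(A_0/K,\chi,s)=L(A_0/K_0,\chi',s)\,L(A_1/K_0,\chi',s).
\]
Both factors have sign $-1$ by the Heegner hypothesis, so the product vanishes to order at least two. The map $\chi'\mapsto\chi$ is at most two-to-one. There are $\gg p^N$ characters $\chi'$, while $h_N\ll p^{2N}$.
\end{proof}

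\begin{thebibliography}{BHHMS}

\bibitem[AN]{AN} E. Aflalo and J. Nekov\'a\v r, \emph{Non-triviality of CM points in ring class field towers}, Israel J. Math. 175 (2010).

\bibitem[Bo]{Bo} F. Bogomolov, \emph{Sur l'alg\'ebricit\'e des repr\'esentations $\ell$-adiques}, C. R. Acad. Sci. Paris 290 (1980).

\bibitem[BHHMS]{BHHMS} C. Breuil, F. Herzig, Y. Hu, S. Morra and B. Schraen, \emph{Gelfand--Kirillov dimension and mod $p$ cohomology for $\mathrm{GL}_2$}, Invent. Math. 234 (2023).

\bibitem[CE]{CE} F. Calegari and M. Emerton, \emph{Completed cohomology---a survey}, London Math. Soc. Lecture Note Ser. 393 (2012).

\bibitem[Ca]{Ca} H. Carayol, \emph{Sur la mauvaise r\'eduction des courbes de Shimura}, Compositio Math. 59 (1986).

\bibitem[Ch]{Ch} G. Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, London Math. Soc. Lecture Note Ser. 414 (2014).

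\bibitem[Co]{Co} C. Cornut, \emph{Mazur's conjecture on higher Heegner points}, Invent. Math. 148 (2002).

\bibitem[CV05]{CV05} C. Cornut and V. Vatsal, \emph{CM points and quaternion algebras}, Doc. Math. 10 (2005), 263--309.

\bibitem[CV07]{CV07} C. Cornut and V. Vatsal, \emph{Nontriviality of Rankin--Selberg $L$-functions and CM points}, London Math. Soc. Lecture Note Ser. 320 (2007).

\bibitem[DPS]{DPS} G. Dospinescu, V. Pa\v sk\=unas and B. Schraen, \emph{Infinitesimal characters in arithmetic families}, arXiv:2012.01041.

\bibitem[Em]{Em} M. Emerton, \emph{On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms}, Invent. Math. 164 (2006).

\bibitem[Ho]{Ho} B. Howard, \emph{Iwasawa theory of Heegner points on abelian varieties of $\mathrm{GL}_2$ type}, Duke Math. J. 124 (2004).

\bibitem[Hun]{Hung} P.-C. Hung, \emph{On the non-vanishing mod $\ell$ of central $L$-values with anticyclotomic twists for Hilbert modular forms}, arXiv:2612.20898.

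\bibitem[Ma]{Ma} B. Mazur, \emph{Modular curves and arithmetic}, Proceedings of the International Congress of Mathematicians (Warsaw, 1983).

\bibitem[Ne07]{Ne07} J. Nekov\'a\v r, \emph{The Euler system method for CM points on Shimura curves}, London Math. Soc. Lecture Note Ser. 320 (2007).

\bibitem[Ne12]{Ne12} J. Nekov\'a\v r, \emph{Level raising and anticyclotomic Selmer groups for Hilbert modular forms of weight two}, Canad. J. Math. 64 (2012).

\bibitem[PQ]{PQ} V. Pa\v sk\=unas and J. Quast, \emph{Infinitesimal characters and Lafforgue's pseudocharacters}, arXiv:2505.03544.

\bibitem[Ro]{Ro} D. Rohrlich, \emph{On $L$-functions of elliptic curves and anticyclotomic towers}, Invent. Math. 75 (1984).

\bibitem[Sa]{Sa} H. Saito, \emph{On Tunnell's formula for characters of $\mathrm{GL}(2)$}, Compositio Math. 85 (1993).

\bibitem[ST]{ST} P. Schneider and J. Teitelbaum, \emph{Algebras of $p$-adic distributions and admissible representations}, Invent. Math. 153 (2003).

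\bibitem[Sk]{Sk} C. Skinner, \emph{A note on the $p$-adic Galois representations attached to Hilbert modular forms}, Doc. Math. 14 (2009).

\bibitem[So]{So} R. Sorgdrager, \emph{Gelfand--Kirillov bound for $p$-adic Banach representations with infinitesimal character for $\mathrm{GL}_2$ and quaternion units}, arXiv:2602.08856.

\bibitem[Tu]{Tu} J. Tunnell, \emph{Local $\epsilon$-factors and characters of $\mathrm{GL}(2)$}, Amer. J. Math. 105 (1983).

\bibitem[VO]{VO} J. Van Order, \emph{Rankin--Selberg $L$-functions in cyclotomic towers, III}, arXiv:1410.4915.

\bibitem[Va]{Va} V. Vatsal, \emph{Uniform distribution of Heegner points}, Invent. Math. 148 (2002).

\bibitem[Wa]{Wa} J.-L. Waldspurger, \emph{Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie}, Compositio Math. 54 (1985).

\bibitem[YZZ]{YZZ} X. Yuan, S.-W. Zhang and W. Zhang, \emph{The Gross--Zagier formula on Shimura curves}, Ann. of Math. Stud. 184 (2013).

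\bibitem[ZH]{ZH} J. Zhao, with an appendix by Y. Hu, \emph{Ramified tori and Gelfand--Kirillov dimension of mod $p$ representations}, arXiv:2611.04350.

\end{thebibliography}

\end{document}
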